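# Anticyclotomic twists of Bianchi modular forms modulo $p$, and non-vanishing of Harris–Soudry–Taylor lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a Bianchi newform of even weight that is not a twist of a base change modulo $p$. Under mild conditions on $p$, we prove that $L(\frac12,\pi\otimes\phi)/\Omega_\pi$ is a $p$-adic unit for a positive proportion of the ring class characters $\phi$ in every layer of an anticyclotomic tower. We deduce that Namikawa's explicit Harris–Soudry–Taylor lift of $\pi$ is non-zero modulo $p$. The proof restricts the modular symbol of $\pi$ to modular curves and uses Taylor–Wiles patching to express the resulting period as a product of two non-zero elements of an integral domain.

## 1. Introduction

Let $F$ be an imaginary quadratic field with ring of integers $\mathfrak o$, discriminant $\Delta$, class number $h_F$ and quadratic character $\eta$. Let $\mathfrak o_C$ be the order of conductor $C$. Let $\pi$ be the cuspidal representation attached to a Bianchi newform over $F$ of even weight $k\ge2$, level $\mathfrak N$ and trivial central character. Put $N\mathbb Z=\mathfrak N\cap\mathbb Z$.

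Fix a prime $p$ and an isomorphism $\mathbb C\cong\mathbb C_p$. Let $\Omega_\pi$ be Hida's canonical period ([Hi], [Na, §7.4]). For a ring class character $\phi$ of conductor prime to $p$, put
$$\mathcal L(\phi)=L(\tfrac12,\pi\otimes\phi)/\Omega_\pi ,$$
using the completed $L$-function. Write $\epsilon$ for the $p$-adic cyclotomic character and $\omega$ for its reduction. Let $\bar\rho_\pi:G_F\to \mathrm{GL}_2(\overline{\mathbb F}_p)$ be the residual representation of $\pi$ ([HST], [Ta], [BH]), twisted to have determinant $\omega$. We assume throughout:

* **(H1)** $p\ge\max(7,2k-1)$ and $p\nmid h_F\,\Delta\, N\prod_{q\mid N}(q^2-1)$.
* **(H2)** $\bar\rho_\pi$ is irreducible, and its Galois conjugate $\bar\rho_\pi^{\,c}$ is not a twist of it.

For example, suppose $\pi$ comes from a non-CM elliptic curve that is not geometrically isogenous to its conjugate. Then both conditions hold for all but finitely many $p$, by [Se2] and Faltings' isogeny theorem.

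**Theorem A.** *Let $\ell\nmid pN\Delta$ be a prime with $\ell^4\not\equiv1\pmod p$. There are an integer $C$ prime to $p\ell$ and a constant $\delta>0$ with the following property. For every $n\ge2$, the value $\mathcal L(\phi)$ is a $p$-adic unit for at least $\delta\ell^n$ characters $\phi$ of $\mathrm{Pic}(\mathfrak o_{C\ell^n})$ of conductor divisible by $\ell^n$.*

Since $\#\mathrm{Pic}(\mathfrak o_{C\ell^n})\asymp\ell^n$, this is a positive proportion.

Let $\theta^*=\sum_S\mathbf a(S)q^S$ be the explicit Harris–Soudry–Taylor lift of $\pi$ constructed in [Na]. Let $Q_S$ be the polynomial of [Na, §7.4]; it equals $1$ when $k=2$.

**Theorem B.** *Suppose also that $\mathfrak N$ is squarefree and prime to $\Delta$, and that Namikawa's condition (LR) holds: $\prod_{\mathfrak w\mid q}\varepsilon(\pi_{\mathfrak w})=1$ for all $q\mid N$. Then $C$ can be taken prime to $N\Delta$, and $\theta^*/\Omega_\pi$ is non-zero modulo $p$. More precisely, for every $n\ge2$ there is an $S$ of discriminant $\Delta(C'\ell^n)^2$, with $C'\mid C$, such that $\langle\mathbf a(S),Q_S\rangle/\Omega_\pi$ is a $p$-adic unit.*

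There is no ordinarity hypothesis. The prime $p$ may divide the Asai $L$-value, which is the case needed in the approach to the Bloch–Kato conjecture through congruences ([Be], [Na]).

### Previous results

For base changes from $\mathbb Q$, anticyclotomic non-vanishing modulo $p$ is due to Vatsal [Va] and Chida–Hsieh [CH]. Hsieh–Namikawa [HN] proved the analogue of Theorem B for Yoshida lifts of pairs of elliptic newforms. These arguments use CM points for quaternion algebras over $\mathbb Q$, which are not available for a general Bianchi form.

For general Bianchi forms of weight $2$, Namikawa [Na0] found unit twists among *all* finite order characters when $h_F=1$, following Ash–Stevens [AS]. Kwon [Kw], extending work of Kim–Sun, treats level and conductors that are powers of one split prime of $F$. His result holds for a positive-density set of residual primes and for exponents in an arithmetic progression. Neither family is anticyclotomic.

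Namikawa [Na] reduced the non-vanishing of $\theta^*$ modulo $p$ to the anticyclotomic problem, and noted that no result on it was known. To our knowledge, even the existence of one unit anticyclotomic twist has remained open.

### The arithmetic input

Besides modularity lifting and level lowering over $\mathbb Q$, we use the following case of the Birch–Swinnerton-Dyer formula. For a weight two newform $g$, let $A_g$ be its divisible $p$-adic Galois module. Let $\Omega_g^+$ be its canonical period, so that its even modular symbol divided by $\Omega_g^+$ is integral and residually non-zero.

**Theorem C (quoted).** *Let $g\in S_2(\Gamma_0(N_g))$ be a newform with $p\nmid N_g$ and $\bar\rho_g$ irreducible. Suppose $\bar\rho_g$ is ramified at a prime $r\,\|\,N_g$ with $r\equiv1\pmod p$ and $a_r(g)=-1$. If the Bloch–Kato Selmer group $H^1_f(\mathbb Q,A_g)$ vanishes, then $L(g,1)/\Omega_g^+$ generates the product of the Tamagawa ideals $\mathrm{Tam}_q(g)$ for $q\mid N_g$.*

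For ordinary $g$ this is [Sk, Theorem B], which rests on [Ka] and [SU]. For non-ordinary $g$ it is the standard consequence (see [Ka, §14]) of Kato's main conjecture. That conjecture is proved under these hypotheses by Fouquet–Wan [FW, Theorem 1.7], and for squarefree $N_g$ by Castella–Liu–Wan [CLW], who also derive the special value formula. Both are preprints. If $N$ is squarefree, as in Theorem B, we need only squarefree $N_g$, so either one suffices.

### Method

As in Ghate's work on Asai values [Gh], we restrict translates of the Bianchi modular symbol to modular curves. The period of a restriction along $\{0,\infty\}$ is an integral combination of the $\mathcal L(\phi)$. Locally on the Hecke algebra over $\mathbb Q$, this period is governed by a product $\lambda\theta$, where $\lambda$ measures the restriction and $\theta$ measures $\{0,\infty\}$.

We show directly that $\lambda\neq0$ modulo $p$, and that this persists when the level is raised. Primes of Bertolini–Darmon type [BD] then kill a Selmer group, as in W. Zhang's work [Zh], and Theorem C controls $\theta$. Finally, Taylor–Wiles patching [TW] places $\lambda$ and $\theta$ in a common integral domain of characteristic $p$.

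The method needs the auxiliary conductor $C$, and it does not give all but finitely many characters in the tower.

## 2. Modular symbols

Let $\mathcal O$ be the ring of integers of a large finite extension of $\mathbb Q_p$, with residue field $\mathbb F$, and put $W=W(\mathbb F)$. We enlarge $\mathcal O$ when necessary. A bar on a vector denotes reduction to $\mathbb F$. All adeles are finite and prime to $p$.

### 2.1. Symbols over $F$

Let $\mathsf V$ be the $\mathcal O$-module $\mathrm{Sym}^{k-2}\otimes\overline{\mathrm{Sym}}{}^{k-2}$, twisted to have trivial central character. Let $\mathcal S_F$ be the module of smooth functions
$$v:\mathrm{PGL}_2(\mathbb A_F)\to\mathrm{Hom}(\mathrm{Div}^0\mathbb P^1(F),\mathsf V),\qquad v(\gamma g)(\gamma D)=\gamma\, v(g)(D)\quad(\gamma\in\mathrm{PGL}_2(\mathfrak o_{(p)})).$$
Put $\mu_v(z)=v(1)(\{z\}-\{\infty\})$. Let $P(v)$ be the coefficient in $\mu_v(0)$ of the monomial fixed by the diagonal torus.

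The Eichler–Shimura–Harder map embeds the prime-to-$p\infty$ part $\Pi$ of $\pi$ in $\mathcal S_F\otimes\mathbb C_p$. Let $\Phi\in\Pi$ be the newvector, scaled to be integral with $\bar\Phi\neq0$. A vector is *spherical at* $q\nmid N$ if it has the form $\Phi_q\otimes v^q$.

Write $a(y)=\mathrm{diag}(y,1)$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. For a compact subgroup $\Lambda\subset\mathbb A_F$, let $e_\Lambda$ be the average over $n(\Lambda)$. For a prime $\mathfrak q$ of $F$ with uniformizer $\varpi_{\mathfrak q}$, put
$$V_{\mathfrak q}=a(\varpi_{\mathfrak q}^{-1}),\qquad U_{\mathfrak q}=\mathrm N\mathfrak q\cdot e_{\mathfrak o_{\mathfrak q}}a(\varpi_{\mathfrak q}).$$
For $\mathfrak q\nmid pN$ we have $(U_{\mathfrak q}+V_{\mathfrak q})\Phi=a_{\mathfrak q}\Phi$, and $a_{\mathfrak q}\equiv\mathrm{tr}\,\bar\rho_\pi(\mathrm{Frob}_{\mathfrak q})$ for almost all $\mathfrak q$.

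For a rational prime $q$ we use the following operators of $\mathrm{PGL}_2(\mathbb Q_q)$:
$$V_q=a(q^{-1}),\quad U_q=q\,e_{\mathbb Z_q}a(q),\quad T_q=U_q+V_q,\quad d_q=1-e_{q^{-1}\mathbb Z_q}=1-q^{-1}V_qU_q .$$
We have $U_qV_q=q$ on $n(\mathbb Z_q)$-invariant vectors. If $q=\mathfrak q\bar{\mathfrak q}$ splits and $v$ is spherical at $q$, then
$$U_qV_{\mathfrak q}v=U_{\bar{\mathfrak q}}v=(a_{\bar{\mathfrak q}}-V_{\bar{\mathfrak q}})v. \tag{1}$$

**Lemma 2.1.** *Let $v\in\Pi$ be integral.*

*(a) If the function $\mu_{\bar v}$ is invariant under a principal congruence subgroup of $\mathrm{SL}_2(\mathfrak o)$, then it is zero.*

*(b) If $\bar v$ is fixed by $n(F_{\mathfrak w})$ for some $\mathfrak w\nmid p$, then $\bar v=0$.*

*Proof.* (a) Let $\mu=\mu_{\bar v}$ be $\Gamma(M)$-invariant, where $M$ is divisible by $p$ and by the level of $v$. For a prime element $\varpi\equiv1\pmod M$,
$$a_{(\varpi)}\mu(z)=\mu(\varpi z)+\sum_{j\bmod\varpi}\mu\big((z+j)/\varpi\big),$$
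with representatives $j\equiv0\pmod M$. Every cusp on the right is $\Gamma(M)$-equivalent to $z$, so the right side is $2\mu(z)$. If $\mu\ne0$, then $\bar\rho_\pi$ is unipotent on the Galois group of the ray class field modulo $M$. By irreducibility it is trivial there. Its image is then abelian, a contradiction.

(b) By smoothness $\bar v$ is fixed by $\mathrm{SL}_2(F_{\mathfrak w})$. For each $g$, the map $\gamma\mapsto\mu_{g\bar v}(\gamma z)-\mu_{g\bar v}(z)$ is then a homomorphism on a congruence subgroup of $\mathrm{SL}_2(\mathfrak o[1/\mathfrak w])$. It is independent of $z$ and has finite image. By the congruence subgroup property [Se1], it vanishes on a smaller congruence subgroup. Now apply (a). ∎

### 2.2. $L$-values

Let $\kappa_v$ be the Kirillov function of $v\in\Pi$ for the standard additive character $\psi\circ\mathrm{Tr}$. Normalize it so that $\kappa_\Phi$ equals $1$ on a generator of the inverse different. Give $\hat{\mathfrak o}^\times$ volume $1$, and put
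$$Z(v,\phi)=\Big(L^{p\infty}(\tfrac12+s,\pi\otimes\phi)^{-1}\int_{\mathbb A_F^\times}\kappa_v(\xi)\phi(\xi)|\xi|^s\,d^\times\xi\Big)\Big|_{s=0}.$$
Hecke's integral [Hi, §8] gives, after adjusting $\Omega_\pi$ by a unit,
$$\int_{\mathfrak o_{(p)}^\times\backslash\mathbb A_F^\times}P(a(y)v)\,\phi(y)\,dy=\mathcal L(\phi)\,Z(v,\phi), \tag{2}$$
where $dy$ has total mass $1$. The Euler polynomials of $\pi\otimes\phi$ away from $p$ are $p$-integral, since their coefficients are Hecke eigenvalues on integral cohomology.

**Lemma 2.2.** *$\mathcal L(\phi)$ is integral.*

*Proof.* We claim that a pure tensor $v$ with integral local Kirillov functions is integral. Induct on the number of places $\mathfrak w$ at which $v_{\mathfrak w}$ is neither $\Phi_{\mathfrak w}$ nor compactly supported. If there are none, $v$ is an integral combination of Borel translates of $\Phi$. Otherwise take such a place. By induction, $(n(x)-1)v$ is integral for all $x\in F_{\mathfrak w}$. If $v$ were not integral, a primitive multiple of $v$ would contradict Lemma 2.1(b).

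Apply this to the vector whose Kirillov function is $\phi^{-1}$ times that of the newvector of $\pi\otimes\phi$. Then $Z(v,\phi)$ is a root of unity. The left side of (2) is an average over the class group, whose order is prime to $p$. ∎

Call a prime $q\ne p$ *good* if $p\nmid q-\eta(q)$. Let $\mathcal V$ be the $\mathcal O$-span of the vectors $e_\Lambda a(y)\Phi$, where $y\in\mathbb A_F^\times$ and $\Lambda$ is supported at finitely many good primes. This module is stable under all $V_{\mathfrak q}$, and under $U_q,U_{\mathfrak q},d_q$ for good $q$ and $\mathfrak q\mid q$.

**Lemma 2.3.** *For $v\in\mathcal V$ there is a product $C$ of powers of good primes such that*
$$P(v)=\sum_{\phi\in\mathrm{Pic}(\mathfrak o_C)^\vee}\mathcal L(\phi)Z(v,\phi),$$
*and every $Z(v,\phi)$ is integral.*

*Proof.* The Kirillov function of $e_\Lambda a(y)\Phi$ is $1_{\Lambda^\perp}(\xi)\kappa_\Phi(\xi y)$. It is integral and invariant under $\hat{\mathfrak o}_C^\times$, where $C=[\Lambda+y\hat{\mathfrak o}:y\hat{\mathfrak o}]$. The formula is Fourier inversion of (2).

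The index $[\hat{\mathfrak o}^\times:\hat{\mathfrak o}_C^\times]$ is prime to $p$. Hence the local integral at each rational prime $q$ is a Laurent series in $q^{-s}$ with integral coefficients. Its product with the Euler polynomial is an integral Laurent polynomial. ∎

### 2.3. Restriction to modular curves

Since $p\ge 2k-1$, we have an integral decomposition under $\mathrm{PGL}_2(\mathbb Z_{(p)})$:
$$\mathsf V=\bigoplus_{j=0}^{k-2}\mathrm{Sym}^{2j}\otimes{\det}^{-j}.$$
The summand $j=0$ is spanned by $(X\bar Y-Y\bar X)^{k-2}$, whose middle coefficient is a unit. Scale this vector to have middle coefficient $1$, and let $\mathsf p:\mathsf V\to\mathcal O$ be the resulting projection.

For $p\nmid M$, let $H_j(M)$ be the $W$-module of modular symbols for $\langle\Gamma_0(M),a(-1)\rangle$ with values in the $j$-th summand. Put $H=H_0$. Say that $v$ has *level $M$* if it is fixed by $K_0(M)\subset \mathrm{PGL}_2(\hat{\mathbb Z})$. Restricting such a $v$ to $\mathrm{PGL}_2(\mathbb A_{\mathbb Q})$ and $\mathbb P^1(\mathbb Q)$ gives symbols $\mathrm{res}_j(v)\in H_j(M)\otimes\mathcal O$. Restriction commutes with the operators $U_q,V_q,d_q$.

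Put $\mathrm{res}=\mathrm{res}_0$, and $P(w)=w(\{0\}-\{\infty\})$ for $w\in H(M)$. Then
$$P(v)=P(\mathrm{res}\,v)\quad\text{if }\mathrm{res}_j(v)=0\text{ for all }j\ge1. \tag{3}$$

Let $\mathbb T(M)$ be the $W$-algebra generated by the $T_q$, for $q\nmid Mp$, acting on $\bigoplus_jH_j(M)$. It is reduced. It carries a pseudocharacter $\mathbf t:G_{\mathbb Q}\to\mathbb T(M)$ of determinant $\epsilon$ with $\mathbf t(\mathrm{Frob}_q)=T_q$.

**Lemma 2.4.** *$\mathbb T(M)$ is generated by the $T_q$ with $q$ good and outside any given finite set.*

*Proof.* By Chebotarev, the subalgebra they generate contains $\mathbf t(\sigma)$ whenever $\omega\eta(\sigma)\ne1$. Choose $\tau$ with $\omega(\tau)^2\neq1$. For $\sigma\in\ker\omega\eta$, use the identity $\epsilon(\tau)\mathbf t(\sigma)=\mathbf t(\sigma\tau)\mathbf t(\tau)-\mathbf t(\sigma\tau^2)$. ∎

## 3. A residual representation in the restriction

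Fix $\ell$ as in Theorem A. All auxiliary primes will be large, distinct and prime to $pN\Delta\ell$.

Let $\Psi\in\mathcal V$ be fixed by $K_0(N\hat{\mathfrak o})$ and spherical outside $N$, with $\bar\Psi\ne0$. For Theorem A we take $\Psi=\Phi$.

For $p\nmid M$, choose a finite Galois extension $K(M)/\mathbb Q$ such that:

* it contains $\mu_{pM}$ and the ray class field of $F$ modulo $p$;
* $\bar\rho_\pi$ and $\mathbf t:G_{\mathbb Q}\to\mathbb T(M)/p$ factor through it;
* it is unramified outside $pM\Delta$ and the primes below those where $\bar\rho_\pi$ ramifies.

**Proposition 3.1.** *There are primes $q_1\equiv q_2\equiv2\pmod p$, a prime $r$ totally split in $K(N_1)$ with $N_1=Nq_1q_2$, and a vector $v_1\in\mathcal V$ of level $N_1r$, spherical outside $N_1r$, such that $w_1=\mathrm{res}(\bar v_1)$ is non-zero and $U_rw_1=-w_1$.*

*Proof.* Split primes of norm $\equiv2\pmod p$ represent every ideal class. So we can choose one, $\mathfrak q_1$ of norm $q_1$, with $\mu:=\mu_{V_{\mathfrak q_1}\bar\Psi}\ne0$. Put $N_0=Nq_1$, and fix $\alpha_0\in(\mathfrak o/p)^\times$ of norm $2$.

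Let $\alpha\equiv\alpha_0\pmod p$ have prime norm $q_2$. Let $r$ be totally split in $K(N_0q_2)$, and write $r=\varpi\bar\varpi$ with $\varpi\equiv1\pmod p$. Put
$$v_0=V_{(\alpha)}V_{\mathfrak q_1}\Psi,\qquad v_1=(1-V_{(\varpi)})(1-V_{(\bar\varpi)})v_0 .$$
By (1), $(U_r+1)v_1=(T_r+1+r-a_{(\varpi)}-a_{(\bar\varpi)})v_0$. After restriction and reduction the operator on the right is $2+1+1-2-2=0$. So $U_rw_1=-w_1$.

Suppose that $w_1=0$ for every choice of $\alpha$ and $\varpi$. Put $m=\mathsf p\circ a(\alpha_0)^{-1}\circ\mu$. Then
$$m(\alpha x)-m(\alpha\varpi x)-m(\alpha\bar\varpi x)+m(\alpha\varpi\bar\varpi x)=0\qquad(x\in\mathbb Q).$$

Let $s\equiv2\pmod p$ be a large prime and take $x=p/s$. The field $K(N_0q_2)$ is unramified at $s$, so $\alpha$ and $\varpi$ can lie in arbitrary classes of $(\mathfrak o/s)^\times$. This group has order prime to $p$, so we may expand $\beta\mapsto m(p\beta/s)$ in characters. Each character $\chi$ that occurs satisfies $(1-\chi(\beta))(1-\chi(\bar\beta))=0$ for all $\beta$. A group is not a union of two proper subgroups, so $\chi=1$. Hence
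$$m(p\beta/s)=m(p/s)\qquad\text{for all }\beta\in\mathfrak o\text{ prime to }s. \tag{4}$$

We now adapt the generation argument of [AS]. Let $\Gamma'\subset\mathrm{SL}_2(\mathfrak o)$ consist of the matrices $\left(\begin{smallmatrix}*&b\\c&d\end{smallmatrix}\right)$ with $p\mid b$, $N_0p\mid c$ and $d\in\mathbb Z+N_0p^2\mathfrak o$. The entry $d$ defines a homomorphism $\Gamma'\to(\mathbb Z/N_0p^2)^\times$. Modulo $p$, the group $\Gamma'$ lies in the rational diagonal torus, which preserves $\mathsf p\circ a(\alpha_0)^{-1}$. So $h(\gamma)=m(\gamma z)-m(z)$ is independent of $z$. It is a homomorphism that kills unipotent elements.

Fix an integer $d_0\equiv2\pmod p$ prime to $N_0$, and let $\gamma\in\Gamma'$ have $d\equiv d_0\pmod{N_0p^2}$. Multiplying on the right by a lower unipotent element, we may assume $c=N_0pc_1$, with $c_1$ of large prime norm. Multiplying next by an upper unipotent element changes $d$ by any multiple of $N_0p^2c_1$. Since $\mathfrak o/c_1$ is a prime field, we may thus assume that $d$ is a large rational prime $s$. By (4),
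$$h(\gamma)=m(b/s)-m(0)=m(p/s)-m(0)=m(p/d_0)-m(0).$$
The last equality holds because a lower unipotent element of $\Gamma'$ maps $p/d_0$ to $p/s$. So $h$ is constant on the coset $d\equiv d_0$. Therefore $m$ is invariant under $\Gamma(N_0p^2)$.

The linear forms $\varphi$ on $\bar{\mathsf V}$ for which $\varphi\circ\mu$ is $\Gamma(N_0p^2)$-invariant form a non-zero $\Gamma_0(N_0)$-stable space. As $\bar{\mathsf V}$ is irreducible under $\mathrm{SL}_2(\mathfrak o/p)$, the function $\mu$ itself is invariant. This contradicts Lemma 2.1(a). ∎

Choose a maximal ideal $\mathfrak m$ of $\mathbb T(N_1r)$ whose idempotent satisfies $e_{\mathfrak m}w_1\neq0$. Let $\bar\rho:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb F)$ be its semisimple Galois representation. We also write $\mathfrak m$ for the corresponding ideal at other levels.

**Lemma 3.2.** *The representation $\bar\rho$ is absolutely irreducible and finite flat at $p$. The group $\bar\rho(I_r)$ has order $p$, and Frobenius at $r$ has both eigenvalues equal to $-1$. Moreover $e_{\mathfrak m}H_j(M)=0$ for $j\ge1$ and $p\nmid M$.*

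*Proof.* Lift $\mathfrak m$ to a weight two eigensymbol of level $N_1r$ whose $U_r$-eigenvalue is $\equiv-1$. By the choice of $r$, the $U_r$-eigenvalues on Eisenstein symbols and on $r$-old symbols are $\equiv1$. So the eigensymbol is cuspidal and new at $r$, with $a_r=-1$. This gives the Frobenius eigenvalues, and shows that inertia acts unipotently.

If $\bar\rho$ were reducible, it would factor through $\mathbb Q(\mu_{pN_1})$. If it were irreducible and unramified at $r$, it would occur at level $N_1$ by level lowering [Ri2, Theorem 1.1]. In both cases Frobenius at $r$ would have trace $2$, a contradiction.

Since $\bar\rho$ is odd and irreducible, it is absolutely irreducible. It is finite flat because the level is prime to $p$. Finally, a cusp form in $H_j(M)$ has Fontaine–Laffaille weights $\{-j,j+1\}$. For $1\le j\le(p-3)/2$, its residual restriction to $I_p$ differs from the one for $j=0$ [Ed, §2]. ∎

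## 4. Hecke modules

Let $\Sigma_0$ be the set of primes dividing $N_1$, and fix $f=3+\max_q\mathrm{ord}_q(N_1)$. Consider finite sets $\Sigma$ of primes that omit $p,r,\ell$ and contain all other primes where $\bar\rho$ ramifies. Put
$$M_\Sigma=r\prod_{q\in\Sigma}q^f,\qquad d_\Sigma=\prod_{q\in\Sigma}d_q,\qquad D_\Sigma=e_{\mathfrak m}d_\Sigma H(M_\Sigma).$$
Let $\mathbb T_\Sigma$ be the image of $\mathbb T(M_\Sigma)$ in $\mathrm{End}(D_\Sigma)$.

Let $R_\Sigma$ be the universal ring for deformations of $\bar\rho$ that have determinant $\epsilon$, are flat at $p$, are unipotently ramified at $r$, and are unramified outside $\Sigma\cup\{p,r\}$. We use three standard facts.

**(F1) Ihara's lemma** [Ri1]. An element of $e_{\mathfrak m}H(M)/p$ fixed by $\mathrm{SL}_2(\mathbb Q_q)$, with $q\neq p$, is zero.

**(F2) The natural map $R_\Sigma\to\mathbb T_\Sigma$ is an isomorphism** ([Wi], [TW], [Di]; see also [DFG, §3]). Every modular deformation does occur in $D_\Sigma$. Indeed, removing the Euler factor at $q$ from a newform gives level exponent $2+\mathrm{Swan}_q(\bar\rho)\le f$.

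**(F3) Both $D_\Sigma$ and $D_\Sigma^\vee=\mathrm{Hom}_W(D_\Sigma,W)$ are free of rank one over $\mathbb T_\Sigma$.** To see this, note that $d_\Sigma$ is a self-adjoint idempotent on $H^1(X_0(M_\Sigma),W)_{\mathfrak m}$. The two signed parts $D^+=D_\Sigma$ and $D^-$ of its image are therefore dual. On them $U_q=0$ for $q\in\Sigma$, $U_r=-1$, and $T_p\in\mathbb T_\Sigma$ [DDT, Lemma 4.1]. Multiplicity one [Ri2, Theorem 5.2] gives $\dim(D^\pm/p)[\mathfrak m]=1$. So $D^\mp$ is cyclic, and it is faithful.

Say that $v\in\mathcal V$ has *type $\Sigma$* if it has level $M_\Sigma$, is spherical outside $\Sigma\cup\{r\}$, and satisfies $d_\Sigma v=v$. For such $v$ put
$$w(v)=e_{\mathfrak m}\mathrm{res}(\bar v)\in D_\Sigma/p.$$

**Lemma 4.1.** *There is a vector $v_2$ of type $\Sigma_0$ with $w(v_2)\ne0$.*

*Proof.* Suppose $w\in e_{\mathfrak m}H(M)/p$ satisfies $d_qU_q^iw=0$ for all $i\ge0$. Then $w$ is fixed by $n(\mathbb Q_q)$, hence by $\mathrm{SL}_2(\mathbb Q_q)$, so $w=0$ by (F1). Now apply a suitable $d_qU_q^i$ to $v_1$ for each $q\in\Sigma_0$ in turn. These primes are good by (H1). ∎

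Put $\mathbb T_0=\mathbb T_{\Sigma_0}/p$, and let $\rho_0:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb T_0)$ be the associated deformation. We use two kinds of auxiliary primes.

* A prime $q$ is *admissible* if $q=\mathfrak q\bar{\mathfrak q}$ splits, $q\not\equiv\pm1\pmod p$, $a_{\mathfrak q}\not\equiv a_{\bar{\mathfrak q}}$, and $\rho_0(\mathrm{Frob}_q)$ is conjugate to $\mathrm{diag}(q,1)$.
* A prime $q$ is a *Taylor–Wiles prime* if it is inert, $q\equiv1\pmod p$, and $\mathrm{tr}\,\bar\rho(\mathrm{Frob}_q)\not\equiv 2,-2,a_{q\mathfrak o}$.

Both kinds are good. This is why the Taylor–Wiles primes are taken inert.

**Lemma 4.2.** *Let $v$ have type $\Sigma$, and let $q\notin\Sigma$ be admissible or Taylor–Wiles. There is a $v'$ of type $\Sigma\cup\{q\}$ such that the trace map $D_{\Sigma\cup\{q\}}\to D_\Sigma$ sends $w(v')$ to a $\mathbb T_\Sigma^\times$-multiple of $w(v)$.*

*Proof.* Let $e_K$ be the average over $K=\mathrm{PGL}_2(\mathbb Z_q)$, computed in characteristic zero. The trace is $q^{f-1}(q+1)e_K$, and this scalar is a unit. Write $T=T_q$.

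*Admissible $q$.* Put $a=a_{\mathfrak q}$ and $b=a_{\bar{\mathfrak q}}$. Using (1), take
$$v'=d_qV_{\mathfrak q}v=V_{\mathfrak q}v-q^{-1}V_q(b-V_{\bar{\mathfrak q}})v.$$
Summing over neighbours in the Bruhat–Tits tree gives
$$e_KV_{\mathfrak q}v=\frac{a}{q+1}v,\qquad e_KV_qv=\frac{T}{q+1}v,\qquad e_KV_qV_{\bar{\mathfrak q}}v=\frac{bT-a}{q(q+1)}v .$$
Hence
$$e_Kv'=\frac{q-1}{q^2(q+1)}\big((q+1)a-bT\big)v.$$
The operator is a unit at $\mathfrak m$, since $T\equiv q+1$ and $a\not\equiv b$.

*Taylor–Wiles $q$.* Put $a=a_{q\mathfrak o}$ and write $\mathfrak o_q=\mathbb Z_q[\vartheta]$. Put
$$\Lambda=\mathbb Z_q(q^{-1}+\vartheta)+q\mathfrak o_q,\qquad\Lambda'=q^{-1}\mathbb Z_q+\mathfrak o_q,\qquad v'=d_qe_\Lambda a(q)v=(e_\Lambda-e_{\Lambda'})a(q)v .$$
Identify the ball $z+q^i\mathfrak o_q$, a vertex of the tree of $\mathrm{PGL}_2(F_q)$, with the vector $n(z)a(q^i)v$. Say that a vertex has position $(i,j)$ if its distance to the subtree of $\mathrm{PGL}_2(\mathbb Q_q)$ is $j$, and its projection to that subtree has distance $i$ from the origin.

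The vector $e_\Lambda a(q)v$ is an average of $q^2$ vertices, and $e_{\Lambda'}a(q)v$ is an average of $q^3$ vertices. Their positions are counted here:

| position | $(1,0)$ | $(3,0)$ | $(0,1)$ | $(2,1)$ |
|---|---|---|---|---|
| $\Lambda$ | $q$ | $0$ | $0$ | $q^2-q$ |
| $\Lambda'$ | $q$ | $q^2-q$ | $q^2-q$ | $(q-1)(q^2-q)$ |

All these vertices lie within distance $3$ of the origin, and $v'$ is fixed by the Borel subgroup of $K$. So $v'$ is fixed by $K_0(q^3)$.

The group $K$ is transitive on the vertices in each of these positions. The operator $e_K$ sends a vertex in position $(i,0)$ to $P_i(T)v$, for a polynomial $P_i$ over $\mathbb Z[1/q(q+1)]$. Here $P_0=1$ and $P_2=(T^2-q-1)/(q^2+q)$. By the Hecke relation over $F$, it sends a vertex in position $(i,1)$ to $(q^2-q)^{-1}(a-T)P_i(T)v$. Therefore
$$e_Kv'=\frac{q-1}{q^2}(P_1-P_3)(T)\,v+\frac{(a-T)\big(T^2-(q+1)^2\big)}{q^4(q+1)}\,v .$$
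The first term vanishes modulo $p$. The second operator is a unit at $\mathfrak m$. ∎

## 5. Choosing the auxiliary primes

Let $\mathcal N\subset G_{\mathbb Q}$ be the closed normal subgroup generated by $I_r$. By Dickson's theorem, after conjugation we have $\bar\rho(\mathcal N)=\mathrm{SL}_2(\mathbb F_0)$ and $\bar\rho(G_{\mathbb Q})\subset\mathbb F^\times\mathrm{GL}_2(\mathbb F_0)$, for a subfield $\mathbb F_0\subset\mathbb F$. Since $\det\bar\rho=\omega$, the preimage of $\mathrm{GL}_2(\mathbb F_0)$ is the kernel of a character $\chi_0$ with $\chi_0^2=1$.

The group $\mathcal N$ acts trivially on $F(\mu_{p^\infty})$, on $\bar\rho_\pi$ and on $\bar\rho_\pi^{\,c}$, because these are unramified at $r$.

We use the usual Chebotarev argument in the following form. Let $X$ be an irreducible $\mathbb F[\mathrm{Gal}(L/\mathbb Q)]$-module with $H^1(L/\mathbb Q,X)=0$. Let $\sigma$ have eigenvalue $1$ on $X$, and let $0\ne c\in H^1(\mathbb Q,X)$. Then $c(G_L)$ spans $X$, so $c(\tau\sigma)\notin(\sigma-1)X$ for some $\tau\in G_L$. Hence $c$ is locally non-zero at infinitely many primes whose Frobenius on $L$ is $\sigma$.

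**Lemma 5.1.** *There is a finite set $\mathcal A$ of admissible primes such that the classes in $H^1(\mathbb Q,\bar\rho)$ unramified outside $\Sigma_0\cup\{p,r\}$ inject into $\bigoplus_{q\in\mathcal A}H^1_{\rm ur}(\mathbb Q_q,\bar\rho)$.*

*Proof.* We claim that the function $(1+\chi_0)(1-\omega^2)(\mathrm{tr}\,\bar\rho_\pi-\mathrm{tr}\,\bar\rho_\pi^{\,c})$ on $G_F$ is not identically zero. Otherwise, (H2) and linear independence of irreducible characters give $\bar\rho_\pi\cong\bar\rho_\pi\otimes\omega^2$ or $\bar\rho_\pi\cong\bar\rho_\pi\otimes\omega^2\chi_0$. Taking determinants gives $\omega^4=1$ on $G_F$, contrary to (H1).

Take $\sigma$ where this function is non-zero. Multiplying by an element of $\mathcal N$, arrange that $\bar\rho(\sigma)=\mathrm{diag}(\omega(\sigma),1)$. Replace $\sigma$ by $\sigma^{p^i}$ with $i$ highly divisible. This preserves the previous conditions and makes $\rho_0(\sigma)$ conjugate to $\mathrm{diag}(\omega(\sigma),1)$.

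Let $L$ be the field cut out over $F(\mu_p)$ by $\rho_0$, $\bar\rho_\pi$ and $\bar\rho_\pi^{\,c}$. Some $\nu\in\mathcal N$ has $\bar\rho(\nu)=-1$, and a suitable $p^i$-th power of it has $\rho_0$-image $-1$. This element is central in $\mathrm{Gal}(L/\mathbb Q)$, so $H^1(L/\mathbb Q,\bar\rho)=0$. Now apply the Chebotarev argument repeatedly. ∎

From now on put $\Sigma=\Sigma_0\cup\mathcal A$. Every $q\in\Sigma$ satisfies $q\not\equiv\pm1\pmod p$.

Let $S$ be the set of $q\in\Sigma$ with $H^2(\mathbb Q_q,\mathrm{ad}^0\bar\rho)\ne0$. By local duality, $q\in S$ exactly when $\bar\rho|_{G_q}\cong\chi_q\otimes(\omega\oplus1)$ with $\chi_q^2=1$. Let $S^+$ be the subset where $\chi_q=1$. Then $\mathcal A\subset S^+$, and $H^0(\mathbb Q_q,\bar\rho)=0$ for $q\in\Sigma\setminus S^+$.

For $q\in S$, every local deformation is given, after twisting by $\chi_q$, by
$$\mathrm{Frob}_q\mapsto\begin{pmatrix}q(1+x_q)&0\\0&(1+x_q)^{-1}\end{pmatrix},\qquad\tau_q\mapsto\begin{pmatrix}1&y_q\\0&1\end{pmatrix},\qquad x_qy_q=0. \tag{5}$$
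Here $\tau_q$ generates tame inertia. One sees this by diagonalizing Frobenius and using $\mathrm{Frob}_q\tau_q\mathrm{Frob}_q^{-1}=\tau_q^q$. We call $y_q=0$ the *unramified branch* and $x_q=0$ the *Steinberg branch*.

Let $W[[u]]=W[[u_1,\dots,u_h]]$ be the versal ring of unramified deformations of $\bar\rho|_{G_\ell}$ with determinant $\epsilon$. The trace $T_\ell\in W[[u]]$ of Frobenius is non-constant modulo $p$.

**Lemma 5.2.** *There is an integer $m\ge0$ with the following property. Put $t=h+m+\#S$ and*
$$R_\infty=W[[u,\ z_1,\dots,z_m,\ x_q,y_q\ (q\in S)]]/(x_qy_q:q\in S).$$
*For every $j\ge1$ there is a set $Q_j$ of $t$ Taylor–Wiles primes $q\equiv1\pmod{p^j}$, together with an isomorphism*
$$R_\infty/\big((1+Y_q)^{p^{m_q}}-1:\ q\in Q_j\big)\cong R_{\Sigma\cup Q_j},\qquad m_q=\mathrm{ord}_p(q-1),$$
*compatible with the local parameters $u,x_q,y_q$. The $Y_q$ lie in the maximal ideal, and $R_\infty/(Y_q:q\in Q_j)=R_\Sigma$.*

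*Proof.* Consider the Selmer structure on $\mathrm{ad}^0\bar\rho$ that is flat at $p$, zero at $S\cup\{\ell\}$, unrestricted at $\Sigma\setminus S$, and unramified elsewhere. At $r$, the unramified classes are the tangent space of the deformation condition. Let $t$ be the dimension of the dual Selmer group.

Choose $\sigma\notin G_F$ acting trivially on $\mu_{p^\infty}$. On the coset $\sigma\mathcal N$, the trace of $\bar\rho$ takes at least $p$ values. So we may assume $\mathrm{tr}\,\bar\rho(\sigma)\neq2,-2,\mathrm{tr}\,\bar\rho_\pi(\sigma^2)$.

Let $L$ be cut out over $F(\mu_{p^j})$ by $\bar\rho,\bar\rho_\pi,\bar\rho_\pi^{\,c}$. The image of $\mathcal N$ in $\mathrm{Gal}(L/\mathbb Q)$ is a normal subgroup isomorphic to $\mathrm{SL}_2(\mathbb F_0)$. Its $H^0$ and $H^1$ on $\mathrm{ad}^0\bar\rho$ vanish [DDT, Lemma 2.48]. So the Chebotarev argument applies to $\mathrm{ad}^0\bar\rho(1)$. It gives a set $Q_j$ of $t$ primes such that the dual Selmer group vanishes once the conditions at $Q_j$ are removed.

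By the Greenberg–Wiles formula, the Selmer group then has dimension $m=t-h-\#S$. By Poitou–Tate duality, global $H^1$ surjects onto the sum of the local $H^1$ modulo the local conditions, and global $H^2$ injects into the sum of the local $H^2$. The first statement gives a surjection $R_\infty\to R_{\Sigma\cup Q_j}$ that is an isomorphism on tangent spaces modulo $p$.

At $q\in Q_j$ the universal deformation is a sum $\chi\oplus\epsilon\chi^{-1}$. Choose $Y_q\in R_\infty$ lifting $\chi(\tau_q)-1$, and let $R'$ be the quotient of $R_\infty$ in the statement. Suppose $R'\to R_{\Sigma\cup Q_j}$ is not injective. Then it factors through a quotient $R''$ of $R'$ such that $R''\to R_{\Sigma\cup Q_j}$ has kernel of length one.

The universal deformation lifts locally to $R''$ at every place. At $S$ use (5), and at $Q_j$ use $Y_q$. At the other places the local conditions are formally smooth. The two duality statements now give a global lift satisfying the deformation conditions. This is a section $R_{\Sigma\cup Q_j}\to R''$. It is surjective because it is an isomorphism on tangent spaces, which is a contradiction.

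The last assertion holds because $Y_q=0$ means that the deformation is unramified at $q$. ∎

## 6. Patching

**Proposition 6.1.** *Let $\mathcal C\subset\mathbb F[[u]]$ be a compact set not containing $0$. There are a set $\Sigma'=\Sigma\cup Q_j$ and a vector $v$ of type $\Sigma'$ with the following property. For every $c\in\mathcal C$, some $\mathsf T\in\mathbb T_{\Sigma'}$ satisfies $P(\mathsf T\,c\,w(v))\neq0$.*

*Proof.* Put $\Sigma_j=\Sigma\cup Q_j$. Starting from $v_2$, Lemma 4.2 gives a vector $v^{(j)}$ of type $\Sigma_j$ such that $w(v^{(j)})$ has non-zero trace in $D_{\Sigma_0}/p$. Choose generators $\mathbf e_j$ of $D_{\Sigma_j}$ and $\mathbf e_j^\vee$ of $D_{\Sigma_j}^\vee$, and write
$$w(v^{(j)})=\lambda_j\mathbf e_j\bmod p,\qquad P|_{D_{\Sigma_j}}=\theta_j\mathbf e_j^\vee,\qquad \lambda_j,\theta_j\in R_\infty .$$
The conclusion holds for $c$ exactly when $c\lambda_j\theta_j\ne0$ in $\mathbb T_{\Sigma_j}/p$.

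Pass to a subsequence along which $\lambda_j\to\lambda$, $\theta_j\to\theta$, and the map from $R_\infty$ to the finite ring $\mathbb T_0$ is constant. By Lemma 5.2 and (F2), the kernel of $R_\infty\to\mathbb T_{\Sigma_j}$ lies in the $j$-th power of the maximal ideal. As $\mathcal C$ is compact, it suffices to show that $c\lambda\theta\ne0$ in $R_\infty/p$ for every non-zero $c\in\mathbb F[[u]]$.

**Step 1: branches on which $\lambda\neq0$.** The trace of $\lambda_j\mathbf e_j$ is non-zero, so $\lambda$ has non-zero image in $\mathbb T_0$. For $q\in\mathcal A$, both $x_q$ and $y_q$ map to zero in $\mathbb T_0$. Hence $\lambda$ is non-zero in $R_\infty/(p,\ x_q,y_q:q\in\mathcal A)$.

This ring is reduced, and its components correspond to choices of a branch at each $q\in S\cap\Sigma_0$. Choose branches on which $\lambda\neq0$. Then $\lambda$ stays non-zero modulo $p$ whichever branches we choose at $\mathcal A$.

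**Step 2: killing the Selmer group.** Let $g$ be a newform giving a point of $R_\Sigma$. The residual Selmer group $H^1_f(\mathbb Q,A_g)[\mathfrak m]$ is defined, up to extension of scalars, by a self-dual Selmer structure on $\bar\rho$. This structure depends only on the branches containing $g$:

* At $p$ it is the flat condition.
* At $r$ and at $q\in\Sigma\setminus S^+$ we have $H^1(\mathbb Q_q,\bar\rho)=0$.
* At $q\in S^+$, the space $H^1(\mathbb Q_q,\bar\rho)$ is the sum of the lines $H^1_{\rm ur}(\mathbb Q_q,\bar\rho)$ and $H^1(\mathbb Q_q,\omega)$. The local condition is the first line on the unramified branch and the second on the Steinberg branch.

Let $\mathrm{Sel}$ be the Selmer group for the branches chosen in Step 1 and the unramified branches at $\mathcal A$. By Lemma 5.1 there is a subset $\mathcal A'\subset\mathcal A$ with
$$\mathrm{Sel}\xrightarrow{\ \sim\ }\bigoplus_{q\in\mathcal A'}H^1_{\rm ur}(\mathbb Q_q,\bar\rho).$$
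Switch to the Steinberg branch at the primes of $\mathcal A'$. By global reciprocity against $\mathrm{Sel}$, a class in the new Selmer group is unramified at $\mathcal A'$, hence zero there. It then lies in $\mathrm{Sel}$, so it is zero.

Let $\mathcal B$ be the quotient of $R_\infty$ defined by these branches. It is a power series ring over $W$ in $t$ variables. These include the $u_i$ and, for each $q\in S$, the surviving variable $s_q\in\{x_q,y_q\}$.

**Step 3: each $s_q$ with $q\in S^+$ divides $\theta$ in $\mathcal B$.** A vector of level prime to $q$ that is killed by $d_q$ is fixed by $\mathrm{SL}_2(\mathbb Q_q)$. By (F1), the map $d_q:D_{\Sigma_j\setminus\{q\}}\to D_{\Sigma_j}$ is therefore injective modulo $p$. So its dual sends $\mathbf e_j^\vee$ to a generator.

Since $P\circ V_q=P$, we have $P\circ d_q=q^{-1}P\circ(q+1-T_q)$ on $D_{\Sigma_j\setminus\{q\}}$. Thus $q+1-T_q$ divides $\theta_j$ in $\mathbb T_{\Sigma_j\setminus\{q\}}=R_{\Sigma_j}/(y_q)$. By (5), $x_q$ divides $q+1-T_q$. In the limit, $\theta\in(x_q,y_q)$. The $s_q$ are distinct variables, so
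$$\theta=\theta'\prod_{q\in S^+}s_q\quad\text{in }\mathcal B$$
for some $\theta'\in\mathcal B$.

**Step 4: $\theta'$ is a unit.** The ring $\mathcal B/(Y_q:q\in Q_j)$ has dimension at least $1$. It is a quotient of $\mathbb T_\Sigma$, which is finite over $W$. So it has a characteristic zero point $\xi_j$, corresponding to a newform. Only finitely many newforms can occur. After passing to a subsequence, the newform is a fixed $g$, and the maps $\xi_j$ on $\mathcal B$ converge to a map $\xi$.

By Step 2, $H^1_f(\mathbb Q,A_g)=0$. By Lemma 3.2, Theorem C applies to $g$. If $N$ is squarefree, then $\bar\rho$ has unipotent inertia at each $q\in\Sigma$. So does $\rho_g$, because $q\not\equiv\pm1\pmod p$. In that case $N_g$ is squarefree.

For $q\ne p$, the product of $\mathrm{Tam}_q(g)$ and $L_q(g,1)^{-1}$ is the Fitting ideal of the finite module $H^0(\mathbb Q_q,A_g)$. This follows by applying $\mathrm{Frob}_q-1$ to $A_g^{I_q}$ and its maximal divisible submodule. By (5), this ideal is $(\xi_j(s_q))$ for $q\in S^+$. It is the unit ideal at $r$ and at the other primes of $\Sigma_j$. Theorem C now gives
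$$\mathrm{ord}_p\big(L^{\Sigma_j}(g,1)/\Omega_g^+\big)=\sum_{q\in S^+}\mathrm{ord}_p\,\xi_j(s_q),$$
where $L^{\Sigma_j}$ omits the Euler factors at $\Sigma_j$. Each term on the right is finite and independent of $j$.

Let $\delta_g$ be the even symbol of $g$ divided by $\Omega_g^+$. Then
$$\pm L^{\Sigma_j}(g,1)/\Omega_g^+=P(d_{\Sigma_j}\delta_g)=\xi_j(\theta_j)\,\mathbf e_j^\vee(d_{\Sigma_j}\delta_g),$$
and the last factor is integral. In the limit, $\mathrm{ord}_p\,\xi(\theta)\le\sum_{q\in S^+}\mathrm{ord}_p\,\xi(s_q)$. So $\xi(\theta')$ is a unit, and hence so is $\theta'$.

We have shown that $c$, $\lambda$ and $\theta$ are all non-zero in the integral domain $\mathcal B/p$. So their product is non-zero. ∎

## 7. Proof of Theorem A

Write $U=U_\ell$. For $v\in\mathcal V$ spherical at $\ell$ and $n\ge2$, put
$$v^\flat=\prod_{\mathfrak l\mid\ell}(1-\mathrm N\mathfrak l^{-1}V_{\mathfrak l}U_{\mathfrak l})v,\qquad v^{[n]}=(U^n-U^{n-1})v^\flat\in\mathcal V .$$

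**Isolating the conductor.** The Kirillov function of $v^\flat$ at $\ell$ is $1_{\mathfrak o_\ell^\times}$. For $n\ge1$, the local zeta integral of $U^nv^\flat$ is therefore
$$\ell^n\int_{\xi\in\mathfrak o_\ell^\times,\ \mathrm{Tr}\,\xi\equiv0\ (\ell^n)}\phi_\ell(\xi)\,d^\times\xi .$$
The domain of integration is $\sqrt\Delta\,(\mathbb Z_\ell+\ell^n\mathfrak o_\ell)^\times$. So the integral equals $\phi_\ell(\sqrt\Delta)\,\ell/(\ell-\eta(\ell))$ if $\phi_\ell$ has conductor exponent at most $n$, and it is zero otherwise. Hence
$$Z(v^{[n]},\phi)=0\quad\text{unless }\ell^n\,\|\,\mathrm{cond}(\phi). \tag{6}$$

**Expressing $v^{[n]}$ through $U$.** Suppose $v$ has level $M$ prime to $\ell$. Write $U^{-1}v=\ell^{-1}V_\ell v$. If $\ell$ is inert, put $a=a_{\ell\mathfrak o}$. Then
$$Uv^\flat=(U-a/\ell+U^{-1})v.$$

If $\ell=\mathfrak l\bar{\mathfrak l}$ splits, put $a=a_{\mathfrak l}$ and $b=a_{\bar{\mathfrak l}}$. When $\mathrm{Tr}\,\xi\equiv0\pmod\ell$, one coordinate of $\xi$ is a unit exactly when the other is. So the factor at $\bar{\mathfrak l}$ may be omitted in computing $Uv^\flat$. Using (1), we get
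$$Uv^\flat=(U-U^{-1}-ab/\ell)v+\ell^{-1}(aV_{\bar{\mathfrak l}}+bV_{\mathfrak l})v,\qquad (U^2-1)V_{\mathfrak l}v=(bU-a)v.$$
It follows that $(U^2-1)Uv^\flat=U^{-1}E_4(U)v$, where
$$E_4(X)=X^4-\tfrac{ab}{\ell}X^3+\big(\tfrac{a^2+b^2}{\ell}-2\big)X^2-\tfrac{ab}{\ell}X+1 .$$
In both cases $v^{[n]}$ has level $M\ell$.

On $H(M\ell)$ we have $U^2-\mathbf t(\mathrm{Frob}_\ell)U+\ell=0$, as one checks on old and new forms. In particular $U$ is invertible there. Define $\mathsf T_*\in\mathbb T(M\ell)$ and a Laurent polynomial $E$ as follows.

* For inert $\ell$: $\mathsf T_*=1$ and $E=X^{-3}(X-1)(X^2-aX/\ell+1)$.
* For split $\ell$: $\mathsf T_*=(\ell+1)^2-\mathbf t(\mathrm{Frob}_\ell)^2$ and $E=X^{-5}(X-1)(\ell^2-X^2)E_4(X)$.

In the split case $\mathsf T_*$ acts as $U^{-2}(U^2-1)(\ell^2-U^2)$. In both cases, therefore,
$$\mathsf T_*\,\mathrm{res}(v^{[n]})=U^nE(U)\,\mathrm{res}(v). \tag{7}$$

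For $w$ of level prime to $\ell$, we have $P(Uw)=P((T_\ell-1)w)$. The quadratic relation for $U$ then gives
$$P(U^nE(U)w)=P(c_nw), \tag{8}$$
where $c_n$ is defined as follows. Put $G=(X-1)E$. Then $c_n$ is the coefficient of $X$ in the remainder of $X^nG(X)$ modulo $X^2-T_\ell X+\ell$.

View $c_n$ in $\mathbb F[[u]]$. Since $X$ is a unit of the profinite ring $\mathbb F[[u]][X]/(X^2-T_\ell X+\ell)$, the map $n\mapsto c_n$ extends continuously to $\nu\in\hat{\mathbb Z}$.

**Lemma 7.1.** *$c_\nu\neq0$ for all $\nu\in\hat{\mathbb Z}$.*

*Proof.* Let $\alpha$ be a root of $X^2-T_\ell X+\ell$ in a finite extension domain of $\mathbb F[[u]]$. Since $T_\ell$ is non-constant, $\alpha=\alpha_0(1+z)$, with $\alpha_0$ constant and $z\neq0$ topologically nilpotent.

If $c_\nu=0$, then $\alpha^\nu G(\alpha)=(\ell/\alpha)^\nu G(\ell/\alpha)$. So $(1+z)^{2\nu}=J(1+z)$ in $\overline{\mathbb F}((z))$, where $J(Y)$ is a constant multiple of $G(\ell/(\alpha_0Y))/G(\alpha_0Y)$. Replacing $1+z$ by $(1+z)^2$ gives $J(Y^2)=J(Y)^2$. A rational function with this property has no zeros or poles in $\overline{\mathbb F}^\times$.

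So the multiset of non-zero roots of $G$ is stable under $x\mapsto\ell/x$. For inert $\ell$ there are $4$ roots, with product $1$. For split $\ell$ there are $8$ roots, with product $-\ell^2$. In both cases stability forces $\ell^4\equiv1\pmod p$, which is excluded. ∎

Apply Proposition 6.1 to $\mathcal C=\{c_\nu:\nu\in\hat{\mathbb Z}\}$. We obtain a vector $v$ of level $M=M_{\Sigma'}$. By (7) and (8), for each $n\ge2$ there is an element $\mathsf T\in e_{\mathfrak m}\mathbb T(M\ell)$ with
$$P\big(\mathsf T\,\mathrm{res}(\bar v^{[n]})\big)\ne0. \tag{9}$$
Only $\mathsf T$ modulo $p$ matters, so finitely many $\mathsf T$ serve for all $n$.

By Lemma 2.4, write each $\mathsf T$ as a polynomial in operators $T_q$ with $q$ good and $q\nmid M\ell\Delta$. Then $v'=\mathsf Tv$ lies in $\mathcal V$ and is spherical at $\ell$. By Lemma 3.2, $\mathrm{res}_j(v'^{[n]})=0$ for $j\ge1$. So by (3) and (9), $P(v'^{[n]})$ is a unit.

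Choose $C$, a product of powers of good primes other than $\ell$, such that the finitely many $v'$ are all fixed by $a(\hat{\mathfrak o}_C^\times)$. By Lemma 2.3 and (6), there is a character $\phi$ of $\mathrm{Pic}(\mathfrak o_{C\ell^n})$, of conductor divisible by $\ell^n$, for which $\mathcal L(\phi)Z(v'^{[n]},\phi)$ is a unit.

The left side of (2) shows that the same holds for every conjugate of $\phi$ over $\mathrm{Frac}\,\mathcal O$. Both factors are integral, so $\mathcal L$ is a unit at all these conjugates. The order of $\phi$ is divisible by $\ell^{n-2}$, so it has at least $\delta\ell^n$ conjugates, for a fixed $\delta>0$. This proves Theorem A. ∎

## 8. Proof of Theorem B

Let $\mathcal P$ be the set of $q\mid N$ that have a prime factor $\mathfrak w_q\nmid\mathfrak N$ in $F$. Put
$$\Psi=\prod_{q\in\mathcal P}(1+V_{\mathfrak w_q})\Phi.$$
This is Namikawa's stabilized vector. An $n(\mathfrak o_{\mathfrak w})$-invariant eigenvector of $V_{\mathfrak w}$ is $n(F_{\mathfrak w})$-invariant, so $\bar\Psi\ne0$ by Lemma 2.1(b). By (LR), $\Psi$ is fixed by the Atkin–Lehner element $W_q\in\mathrm{PGL}_2(\mathbb Q_q)$ for every $q\mid N$. We run §§3–7 with this $\Psi$.

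**Removing the ramification at $N$.** A symbol fixed by $W_q$ and killed by $d_q$ is fixed by $\mathrm{SL}_2(\mathbb Q_q)$. So in Lemma 4.1 we can take $i=0$ at every $q\mid N$. The vector in (9) is then $v=\prod_{q\mid N}d_q\,v^\circ$, where $v^\circ$ is obtained from $\Psi$ by operators away from $N\Delta$.

On $W_q$-invariant cuspidal symbols whose level is exactly divisible by $q$, we have
$$P(d_qw)=P\Big(\frac{q+1-\mathbf t(\mathrm{Frob}_q)}{2q}\,w\Big).$$
For an old symbol $w=(1+V_q)w_0$, both sides equal $q^{-1}P((q+1-T_q)w_0)$. For a new symbol we have $a_q=-1$, and both sides equal $(1+q^{-1})P(w)$.

So (9) holds with $v^\circ$ in place of $v$, after changing $\mathsf T$. The end of §7 then gives $C$ prime to $N\Delta$. The zeta integral now contains the factor $\prod_{q\in\mathcal P}(1+\phi(\mathfrak w_q))$. This factor is therefore also a unit for the characters $\phi$ obtained.

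**Fourier coefficients.** Let $C_1=C'\ell^n$ be the conductor of one such character. Let $S_y$, for $y\in\mathrm{Pic}(\mathfrak o_{C_1})$, be the forms of discriminant $\Delta C_1^2$ in [Na, Proposition 7.6]. For every character $\phi$ of $\mathrm{Pic}(\mathfrak o_{C_1})$, the Bessel period computation of [Na] gives, up to a $p$-adic unit,
$$\sum_y\phi(y)\frac{\langle\mathbf a(S_y),Q_{S_y}\rangle}{\Omega_\pi}\doteq\mathcal L(\phi)\prod_{q\in\mathcal P}(1+\phi(\mathfrak w_q))^2\prod_{q\mid C_1}Z_q(e_{C_1^{-1}\mathbb Z_q}\Phi_q,\phi_q). \tag{10}$$
Here $Z_q$ is the local factor of $Z$. The factorization and the factors away from $C_1$ are [Na, Lemmas 7.3, 8.2, 8.4 and Proposition 7.6]. Since [Na] treats only split primes dividing the conductor, we compute the factor at any $q^c\,\|\,C_1$.

That factor is $\pm q^{-2c}$ times an integral of the zeta integrals of translates $h\Phi_q$. The element $h$ runs over the special orthogonal group modulo the stabilizer of the diagonal matrices. It is subject to the condition that $h^{-1}\cdot\mathrm{diag}(z,\bar z)$ be integral for all $z\in\mathbb Z_q+q^c\mathfrak o_q$.

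In the Iwasawa decomposition of $h$, this condition forces the torus part to be integral modulo the stabilizer. For $h=n(b)$ the matrix in question is $\left(\begin{smallmatrix}z&z\bar b-b\bar z\\0&\bar z\end{smallmatrix}\right)$. It is integral for all such $z$ exactly when $b\in q^{-c}\mathbb Z_q+\mathfrak o_q$. Summing over $b$ modulo $\mathfrak o_q$ gives $q^ce_{q^{-c}\mathbb Z_q}\Phi_q$. This proves (10).

The right side of (10) is always integral, and $\#\mathrm{Pic}(\mathfrak o_{C_1})$ is prime to $p$. So each $\langle\mathbf a(S_y),Q_{S_y}\rangle/\Omega_\pi$ is integral.

For our character of conductor exactly $C_1$, only units contribute to the local zeta integral at $q^c\,\|\,C_1$. It equals
$$\frac{\phi_q(\sqrt\Delta)}{q^{c-1}(q-\eta(q))},$$
which is a unit because $q$ is good. So the right side of (10) is a unit, and therefore some $\langle\mathbf a(S_y),Q_{S_y}\rangle/\Omega_\pi$ is a unit. ∎
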